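\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}

\newcommand\CC{\mathcal C}
\newcommand\VV{\mathcal V}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\mm{\mathfrak m}
\newcommand\TT{\mathsf T}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\lw}{lw}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}

\title[Counting ideals in a linkage class]
{Counting the ideals of a linkage class\\ in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

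\keywords{Ideal, enumeration, linkage, mass formula, Coxeter group, Hilbert scheme}

\subjclass[2020]{(Primary) 13C40, 14C05, 11M41 (Secondary) 05A30, 20F55, 20G44, 60J10}

\begin{document}

\begin{abstract}
We count the ideals of finite codimension of the algebra of Laurent polynomials in $c$~variables
over~$\FF_q$ after sorting them according to their local linkage classes.
For every $c\geq 2$, each of the resulting genera contains asymptotically $\kappa q^{cn}$ ideals of codimension~$n$,
with $0<\kappa<\infty$. The constant~$\kappa$ is a product of local masses.
We prove that every linkage class has finite mass, and we compute the mass of the class of complete intersections:
it is a quotient of two explicit $q$-series whose terms are indexed by the Dynkin diagrams of types $A$, $D$ and~$E$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $c\geq 2$ and consider the algebra $A = \FF_q[X_1^{\pm1},\ldots,X_c^{\pm1}]$
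over the field with $q$~elements.
For $c=2$, Kassel and Reutenauer\,\cite{KR} computed the number of its ideals of codimension~$n$, which has order~$q^{2n}$.
For $c\geq 3$ the order~$q^{cn}$ suggested by the radical ideals is far too small:
by Iarrobino's construction\,\cite{Ia} there are at least $q^{an^{2-2/c}}$ ideals, for some $a>0$.
Our purpose is to show that linkage cuts the set of all ideals into pieces each of which has exactly the order~$q^{cn}$,
and to obtain an explicit constant for the principal piece.

The main result is local. Let $(R,\mm)$ be a complete Gorenstein local ring of dimension~$c$ with residue field~$\FF_q$,
for instance $\FF_q[[X_1,\ldots,X_c]]$. An ideal is \emph{open} if it has finite index; the unit ideal is allowed.
Two open ideals $I$ and~$I'$ are \emph{linked} if $I' = K:I$ for an open ideal $K\subseteq I$ generated by $c$~elements.
This relation is symmetric. The classes of the equivalence relation it generates are the \emph{linkage classes}.
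The class of~$R$ contains the complete intersections, and its members are called \emph{licci}.
We define the \emph{mass} of a class~$\CC$ by
\[
\mass(\CC) = \sum_{I\in\CC} \, |R/I|^{-c}.
\]

Write $(x)_m = (1-x)\cdots(1-x^m)$. For a Dynkin diagram~$\Delta$ whose Weyl group has degrees $d_1,\ldots,d_m$, set
\[
\eps(\Delta) = \prod_{k=1}^m \frac{-x^{d_k-1}}{1-x^{d_k}} \, .
\]
Let $\TT_{i,j,l}$ be the tree formed by a central node and three arms having $i$, $j$ and~$l$ further nodes ($i,j,l\geq0$).
For $c\geq1$ put
\begin{equation}\label{def-Psi}
\Psi_c(x) = \frac{(1-x)^2}{(x)_{c-1}} + \sum_{i=0}^{c-2} \, \frac{1}{(x)_{c-2-i}} \, \sum_{j,l} \, \eps(\TT_{i,j,l}),
\end{equation}
the inner sum being restricted to those $j,l$ for which $\TT_{i,j,l}$ is a Dynkin diagram.

\begin{theorem}\label{th-main}
(a) Every linkage class of open ideals of~$R$ has finite mass.

(b) The mass of the class of licci ideals depends only on $c$ and~$q$. It is equal to
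\[
M_c(q) = \frac{\Psi_{c-1}(q^{-1})}{\Psi_c(q^{-1})} \, .
\]
\end{theorem}

Part\,(b) is proved in Section\,\ref{sec-licci}, in a sharper form which keeps track of the number of generators and of the type
(Theorem\,\ref{th-weighted}). Part\,(a) is proved in Section\,\ref{sec-general}.

We have $\Psi_1 = (1-x)^2$ and $\Psi_2 = (1-x)(x)_\infty$, so that $M_2(q) = \prod_{i\geq2}(1-q^{-i})^{-1}$.
The diagrams of types $D$ and~$E$ enter with the third variable:
\begin{multline*}
\Psi_3 = (x)_\infty - \frac{x}{1+x} + \frac{x^3(1-2x^3)}{(1-x^2)(1-x^3)} \\
+ \eps(D_4) + 2\sum_{m\geq5}\eps(D_m) + \eps(E_6) + 2\,\eps(E_7) + 2\,\eps(E_8).
\end{multline*}
This gives $M_3(q) = 1 + q^{-3} + q^{-4} + 2q^{-5} + 3q^{-6} + 5q^{-7} + 7q^{-8} + \cdots$ and $M_3(2) \approx 1.463$.

We draw three consequences. For a maximal ideal~$P$ of~$A$, let $\widehat A_P$ be the completion and $q_P = |A/P|$.
Two ideals $I,J$ of finite codimension of~$A$ have the same \emph{genus} if $I\widehat A_P$ and~$J\widehat A_P$
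belong to the same linkage class for every~$P$. The \emph{principal genus} consists of the locally licci ideals.

\begin{coro}\label{cor-genus}
The number of ideals of codimension~$n$ of~$A$ in a genus with local classes~$\CC_P$ is asymptotic to $\kappa \, q^{cn}$
as $n\to\infty$, where
\[
\kappa = \rho \, \prod_P \, (1-q_P^{-c}) \, \mass(\CC_P),
\qquad
\rho = \prod_{j=1}^c \, (1-q^{-j})^{(-1)^{j+1}\binom cj},
\]
and $0<\kappa<\infty$. For the principal genus, $\mass(\CC_P) = M_c(q_P)$ for all~$P$.
\end{coro}

In two variables all ideals of finite codimension are locally licci\,\cite{PS}. The product then reduces to $\kappa = 1-q^{-1}$,
in accordance with\,\cite{KR}. In three variables the locally licci ideals are smooth points of the Hilbert scheme,
and Jelisiejew, Ramkumar and Sammartano\,\cite{JRS} conjecture that they are all the smoothable smooth points.
They include the Gorenstein ideals, which can be counted separately.

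\begin{coro}\label{cor-Gor}
Let $c=3$. The number of ideals~$I$ of codimension~$n$ such that $A/I$ is Gorenstein is asymptotic to
\[
q^{3n} \, \rho \, \prod_P \, (1-q_P^{-3}) \Bigl( \, \prod_{i\geq1}(1+q_P^{-i}) - \frac{1}{q_P-1} \Bigr).
\]
\end{coro}

The last consequence explains where the weight $|R/I|^{-c}$ comes from.
A \emph{random link} of an open ideal~$I$ is the ideal $(f_1,\ldots,f_c):I$, where the $f_i$ are independent and
Haar distributed in~$I$.

\begin{coro}\label{cor-walk}
Start from any open ideal of~$R$, with class~$\CC$, and take successive random links.
Almost surely, each $I\in\CC$ occurs with the positive limiting frequency $|R/I|^{-c}/\mass(\CC)$.
\end{coro}

Let us describe the earlier work on which we draw.
The relation between licci ideals and Kac--Moody groups with three-armed diagrams is due to
Guerrieri, Ni and Weyman\,\cite{GNW1,GNW2,GNW3}, following Sam and Weyman\,\cite{SW}.
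Working in characteristic zero, they classify licci ideals of height three by means of Schubert varieties,
and they construct examples in all heights. Section\,\ref{ssec-vectors} is an integral version of their construction,
for which we give a direct proof; we do not need their classification.
Section\,\ref{sec-general} uses the generic links of Huneke and Ulrich\,\cite{HU}.
Weights arising from Haar measure are familiar from the Cohen--Lenstra heuristics\,\cite{FW}.
Markov chains on Coxeter groups like the one in Section\,\ref{ssec-lw} were studied by Diaconis and Ram\,\cite{DR},
and the convergence of a growth series at~$q^{-1}$ is the criterion for finite covolume found by Carbone and Garland\,\cite{CG}
and by R\'emy\,\cite{Re}.

Our starting point is that random linkage is a reversible Markov chain for the weights~$|R/I|^{-c}$.
The mass of a class can therefore be read off from return probabilities, and we compare these with the return probabilities
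of a chain on a Coxeter group.

\begin{rem}
We do not compute the masses of the other classes, nor the total number of ideals of codimension~$n$.
In particular we do not address the polynomiality question raised in\,\cite{GMMR}.
For $c\geq3$ the sum of the masses of all classes is infinite, as one sees from the ideals lying between
$\mm^{k+1}$ and~$\mm^k$.
\end{rem}

Here is the plan. Section\,\ref{sec-prelim} collects what we need on linkage, random links and growth series.
In Section\,\ref{sec-model} we parametrize chains of links by vectors of a highest weight module.
The two parts of Theorem\,\ref{th-main} occupy Sections\,\ref{sec-licci} and\,\ref{sec-general},
and the corollaries are deduced in Section\,\ref{sec-cor}.

\section{Preliminaries}\label{sec-prelim}

Whenever $x$ is not a variable, it stands for~$q^{-1}$.

\subsection{Links and Koszul cocycles}\label{ssec-links}

Let $S$ be a Gorenstein local ring of any dimension. We call an ideal \emph{admissible} if it is either
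Cohen--Macaulay of height~$c$ or equal to~$S$. A \emph{complete intersection} is an admissible ideal generated by $c$~elements.
If $\dim S = c$, then admissible means of finite colength.

Denote by $g(M)$ the minimal number of generators of a module~$M$, and by $r(I)$ the type of~$S/I$.
Thus $g(S)=1$ and $r(S)=0$.
Let $K$ be a complete intersection contained in an admissible ideal~$I$. By\,\cite{PS} the \emph{link} $I' = K:I$
is admissible, $K:I' = I$, and $I'/K$ is the canonical module of~$S/I$. In particular,
\begin{equation}\label{eq-gr}
g(I'/K) = r(I), \qquad g(I/K) = r(I').
\end{equation}
Links are preserved by localization and by flat extension to a Gorenstein local ring.
We shall often use the fact that $\GL_m(S)$ acts transitively on the $m$-tuples generating a given ideal.

For $f\in S^m$ with $m\geq c$, set
\[
Z(f) = \{ p\in \Lambda^c S^m \; | \; f\wedge p = 0\}, \qquad H(f) = Z(f)/(f\wedge \Lambda^{c-1}S^m).
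\]
An element $\gamma\in\GL_m(S)$ identifies $Z(f)$ with~$Z(\gamma f)$ and $H(f)$ with~$H(\gamma f)$.
Let $p^0$ be the coefficient of $e_1\wedge\cdots\wedge e_c$ in~$p$. The following fact is classical.

\begin{lemma}\label{lem-Koszul}
Let $I=(f_1,\ldots,f_m)$, and suppose that $K=(f_1,\ldots,f_c)$ is a complete intersection.
Then $p\mapsto p^0$ maps $Z(f)$ onto $K:I$ and induces an isomorphism $H(f)\cong (K:I)/K$.
\end{lemma}

\begin{proof}
The Koszul cochain complex of~$f$ is the tensor product of those of $(f_1,\ldots,f_c)$ and of $(f_{c+1},\ldots,f_m)$.
The first factor maps quasi-isomorphically onto~$S/K$, placed in degree~$c$.
Hence $H(f)$ is the annihilator of $f_{c+1},\ldots,f_m$ in~$S/K$. The coboundaries are mapped onto~$K$.
\end{proof}

\subsection{Random links}\label{ssec-random}

We return to the compact ring~$R$. All Haar measures have total mass one.

\begin{lemma}\label{lem-Haar}
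Let $J$ be any ideal of~$R$ and let $f$ be Haar distributed in~$J^{\oplus c}$.
Almost surely, every prime ideal $\mathfrak p\neq\mm$ containing $f_1,\ldots,f_c$ contains~$J$.
In particular, if $J$ is open, then so is $(f_1,\ldots,f_c)$.
\end{lemma}

\begin{proof}
If $\mathfrak p\neq\mm$ and $J\not\subseteq\mathfrak p$, then $J/(J\cap\mathfrak p)$ is infinite, so that
$J\cap\mathfrak p$ has measure zero in~$J$. By induction on~$i$, almost surely the minimal primes of $(f_1,\ldots,f_i)$
which do not contain~$J$ have height at least~$i$.
\end{proof}

For open ideals $I,I'$, let $\nu(I,I')$ be the measure of the set of $f\in R^c$ generating an open ideal which links $I$ to~$I'$.
It is symmetric in $I,I'$. It is positive if $I$ and~$I'$ are linked, since the tuples generating a given open ideal form an open set.
Random linkage has the transition probabilities
\begin{equation}\label{eq-walk}
\PP(I\to I') = |R/I|^c \, \nu(I,I'),
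\end{equation}
hence is reversible for the weights~$|R/I|^{-c}$.

We also need a truncated version, depending on two integers $d,t\geq1$. Put
\[
\theta_m(j) = \prod_{i=0}^{j-1} (1-x^{m-i}).
\]
This is the probability that $m$ random vectors span~$\FF_q^j$. It vanishes for $j>m$ and increases to~$1$ as $m\to\infty$.
Define
\begin{align*}
\pi(I) &= |R/I|^{-c} \, \theta_{c+d}(g(I)) \, \theta_t(r(I)), \\
\pi'(I) &= |R/I|^{-c} \, \theta_{c+t}(g(I)) \, \theta_d(r(I)).
\end{align*}
Given $I$ with $\pi(I)>0$, choose a Haar distributed $(c+d)$-tuple in~$I$, conditioned to generate~$I$.
Equivalently, apply a Haar distributed element of~$\GL_{c+d}(R)$ to a fixed generating tuple.
Link $I$ by the first $c$~entries. By\,\eqref{eq-gr} the link~$I'$ satisfies $\pi'(I')>0$.
Next link~$I'$ in the same way with $t$ in place of~$d$, and continue alternately.
We call the resulting sequence $I_0,I_1,I_2,\ldots$ the \emph{$(d,t)$-chain}.

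Once the first $c$~entries generate~$K$, the last $d$ ones have to generate~$I/K$. So the first step has the probabilities
\begin{equation}\label{eq-trunc}
\PP_{d,t}(I\to I') = |R/I|^c \, \nu(I,I') \, \frac{\theta_d(r(I'))}{\theta_{c+d}(g(I))} \, ,
\end{equation}
and $\pi(I)\,\PP_{d,t}(I\to I') = \pi'(I')\,\PP_{t,d}(I'\to I)$.
Therefore $(I_{2m})_m$ is reversible for~$\pi$ and has positive holding probabilities.
As $d,t\to\infty$, \eqref{eq-trunc} tends to\,\eqref{eq-walk}. Consequently the law of any finite initial segment
of the $(d,t)$-chain tends in total variation to the corresponding law for random linkage.

We use the following standard facts (see\,\cite[Ch.\,1]{No}). Consider an irreducible countable Markov chain
with positive holding probabilities, reversible for weights of total mass~$\Sigma\leq\infty$.
The probability of being at a state of weight~$w$ after $m$~steps tends to~$w/\Sigma$.
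If $\Sigma<\infty$, then the chain is recurrent and the mean return time to that state is~$\Sigma/w$.

\subsection{Growth series}\label{ssec-growth}

Label the nodes of $\TT_{c-2,d,t}$ so that
\[
1,\ldots,c-1,y_1,\ldots,y_d \qquad\text{and}\qquad 1,\ldots,c-1,z_1,\ldots,z_t
\]
are two paths; the central node is~$c-1$. Let $W_c$ be the Coxeter group of this diagram and
$W_c(x)=\sum_w x^{\ell(w)}$ its growth series. Removing the node~$1$ gives the parabolic subgroup~$W_{c-1}$,
where $W_1$ is of type $A_d\times A_t$. The series
\[
\Omega_{d,t}(x) = W_c(x)/W_{c-1}(x)
\]
counts minimal coset representatives by length. Its coefficients increase with $d$ and~$t$.

\begin{prop}\label{prop-growth}
As $d,t\to\infty$, the series $\Omega_{d,t}$ tends coefficientwise to a series $\Omega_\infty$ whose radius of convergence
exceeds~$1/2$. For $0\leq x\leq 1/2$ we have $\Psi_c(x)>0$ and
\[
(1-x)\,\Omega_\infty(x) = \Psi_{c-1}(x)/\Psi_c(x).
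\]
\end{prop}

\begin{proof}
Steinberg's formula\,\cite[\S\,1]{St} states that $1/W(x) = \sum_J (-1)^{|J|}/W_J(x^{-1})$ for a Coxeter group~$W$,
where $J$ runs over the sets of nodes generating a finite subgroup~$W_J$.
Group the sets~$J$ according to their component~$\TT_{i,j,l}$ containing the central node, if there is one.
When $m$~nodes of an arm lie outside this component, the first of them is not in~$J$ and the others are unconstrained.
They contribute the inverse of the growth series of type~$A_{m-1}$, namely $(1-x)^m/(x)_m$. Hence
\begin{multline}\label{eq-Steinberg}
\frac{1}{(1-x)^{c-1+d+t}\,W_c(x)}
= \frac{(1-x)^2}{(x)_{c-1}(x)_{d+1}(x)_{t+1}} \\
+ \sum_{i,j,l} \frac{\eps(\TT_{i,j,l})}{(x)_{c-2-i}(x)_{d-j}(x)_{t-l}} \, ,
\end{multline}
the sum being over the Dynkin diagrams with $i\leq c-2$, $j\leq d$, $l\leq t$. This also holds for $c=1$, with an empty sum.
The right-hand side tends to $\Psi_c/(x)_\infty^2$, which proves the identity of the proposition for formal power series.

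To prove convergence, let $B_{c,d,t}(x)$ count the minimal coset representatives for the parabolic subgroup obtained
by removing the central node. Its coefficients increase with $c$, $d$ and~$t$.
Coefficientwise we have $\Omega_{d,t}\leq (1+x+\cdots+x^{c-2})\,B_{c,d,t}$: there is equality for $c=2$, and for $c\geq3$ the
group $W_{c-1}$ has a parabolic subgroup of type $A_{c-3}\times A_d\times A_t$.
By\,\eqref{eq-Steinberg}, the limit of $B_{c,d,t}$ as $c,d,t\to\infty$ is $(1-x)^2/\Phi$, where
\[
\Phi(x) = (1-x)^2 + \sum_{i,j,l} \eps(\TT_{i,j,l})
\]
and the sum is over all Dynkin triples. The function~$\Phi$ is holomorphic in the unit disc.
By Pringsheim's theorem on series with non-negative coefficients, it is enough to show that $\Phi>0$ on~$[0,1/2]$.

The diagram $A_1$ occurs once in the sum, and $A_m$ occurs $3(m-1)$ times for $m\geq2$.
Evaluating Euler's identity
\[
\sum_{k\geq0} \frac{(-s)^k x^{k(k-1)/2}}{(x)_k} = \prod_{i\geq0}(1-sx^i)
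\]
and its derivative at $s=1$, we find
\begin{equation}\label{eq-typeA}
\sum_{m\geq1}\eps(A_m) = -x, \qquad \sum_{m\geq1}(m-1)\,\eps(A_m) = (1-x)(x)_\infty - 1 + 2x .
\end{equation}
Let $0\leq x\leq 1/2$. The diagrams of types $D$ and~$E$ have a non-negative total contribution.
Indeed, $\eps(D_4)\geq x^{12}$, whereas in each rank $m\geq5$ there are at most nine triples, each with
$|\eps|\leq (4/3)^m x^{m(m-1)}$, and $9\sum_{m\geq5}(4/3)^m \, 2^{12-m(m-1)}<1$.
The pentagonal number theorem gives $(x)_\infty\geq 1-x-x^2+x^5$. Thus
\begin{align*}
\Phi(x) &\geq (1-x)^2 - \frac{x}{1-x^2} + 3x^3 + 3x^5(1-x) \\
&= (1-2x)(1-x-x^2) + x^5\Bigl(3(1-x)-\frac1{1-x^2}\Bigr) > 0 .
\end{align*}
The identity $(1-x)\,\Omega_\infty\Psi_c = \Psi_{c-1}$ now holds on~$[0,1/2]$, and $\Psi_c>0$ follows by induction on~$c$.
\end{proof}

The expressions for $\Psi_2$ and~$\Psi_3$ in the introduction follow from\,\eqref{def-Psi} and\,\eqref{eq-typeA}.

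\section{Parametrizing links by a highest weight module}\label{sec-model}

Let $V$ be the irreducible highest weight module over the Kac--Moody algebra of~$\TT_{c-2,d,t}$ whose highest weight~$\omega$
is the fundamental weight of the node~$1$. Denote by $\alpha_i$ the simple roots, by $E_i,F_i$ the Chevalley generators,
and by $v$ a highest weight vector. Let $V_\ZZ$ be the lattice generated by~$v$ under the divided powers of the~$F_i$,
and let $V_S = V_\ZZ\otimes S$. We refer to\,\cite{Ma} for Kac--Moody algebras and groups.

\subsection{The ideals attached to a vector}\label{ssec-vectors}

Let $S$ be a local ring. The two paths of the diagram give actions of $\SL_{c+d}(S)$ and~$\SL_{c+t}(S)$ on~$V_S$.
We extend the first one to $L(S) = \GL_{c+d}(S)$ by letting $\mathrm{diag}(1,\ldots,1,a)$ multiply the vectors of weight
$\omega-\sum k_i\alpha_i$ by~$a^{k_{y_d}}$. We extend the second one to $L'(S) = \GL_{c+t}(S)$ similarly.
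Let $\VV(S)$ be the orbit of~$v$ under the group generated by $L(S)$ and~$L'(S)$.
It consists of the vectors obtained from~$v$ by products of operators $\exp(aE_i)$ and $\exp(aF_i)$, with $a\in S$.

Applying to~$v$ the operators~$F_i$ along the two paths, we obtain vectors $e_1=v,e_2,\ldots,e_{c+d}$
and $e'_1,\ldots,e'_{c+t}$, with $e'_i=e_i$ for $i\leq c$.
They are bases of extremal weight spaces, whose weights we call $\mu_i$ and~$\mu'_i$.
Let $f(u)\in S^{c+d}$ and $f'(u)\in S^{c+t}$ be the corresponding coordinates of a vector $u\in V_S$.
The $e_i$ span the sum of the weight spaces with $k_{z_1}=\cdots=k_{z_t}=0$, so that
$f(\gamma u)=\gamma f(u)$ for $\gamma\in L(S)$. Likewise $f'$ is $L'(S)$-equivariant. Set
\[
I(u) = (f_1,\ldots,f_{c+d}), \qquad I'(u) = (f'_1,\ldots,f'_{c+t}), \qquad K(u) = (f_1,\ldots,f_c).
\]

\begin{lemma}\label{lem-quadric}
There are $L(S)$-equivariant linear maps $p_1,\ldots,p_t : V_S\to\Lambda^cS^{c+d}$ such that $p_j(u)^0 = f'_{c+j}(u)$.
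For $u\in\VV(S)$ we have $f(u)\wedge p_j(u)=0$.
\end{lemma}

\begin{proof}
The extremal weight $\mu'_{c+j}$ restricts to the $c$-th fundamental weight of~$\SL_{c+d}$.
Hence $\mu'_{c+j}+\alpha_i$ is not a weight of~$V$ for any node~$i$ of~$L$.
The linear form $f'_{c+j}$ is therefore a lowest weight vector generating a copy of the dual of $\Lambda^c\QQ^{c+d}$.
This defines~$p_j$. It is defined over~$\ZZ$, because its coordinates are the translates of $f'_{c+j}$ by signed permutation matrices.

The subgroup $\SL_t$ with nodes $z_2,\ldots,z_t$ commutes with~$L$, fixes~$f$, and contains signed permutations of the forms~$f'_{c+j}$.
So we may take $j=1$ in the last assertion. This is a polynomial identity in the parameters~$a$ of the exponentials,
and we may work in characteristic zero. Then $u\otimes u$ belongs to the submodule generated by $v\otimes v$ under the~$F_i$.

By equivariance it suffices to consider the coefficient $\beta(u\otimes u')$ of $e_1\wedge\cdots\wedge e_{c+1}$ in $f(u)\wedge p_1(u')$.
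We have $\beta(v\otimes v)=0$, and we claim that $\beta(F_i\sigma)=0$ for all nodes~$i$ and all symmetric tensors~$\sigma$.
For the nodes of~$L$ this follows from equivariance.
The form~$\beta$ is supported in weight $\mu_{c+1}+\mu'_{c+1}$, which settles the nodes $z_2,\ldots,z_t$.
For $i=z_1$ we may assume that $\sigma$ has weight $\mu_{c+1}+\mu_c$, that is, $\sigma = e_c\otimes e_{c+1}+e_{c+1}\otimes e_c$.
Put $e=e_1\wedge\cdots\wedge e_{c-1}$. Then $p_1(F_{z_1}e_c)=e\wedge e_c$.
Since $F_{y_1}$ and~$F_{z_1}$ commute, we also have $p_1(F_{z_1}e_{c+1})=e\wedge e_{c+1}$.
The claim follows from $e_c\wedge e\wedge e_{c+1}+e_{c+1}\wedge e\wedge e_c=0$.
\end{proof}

Now let $S$ be Gorenstein. We say that $u\in\VV(S)$ is \emph{linked} if $I(u)$ is admissible, $K(u)$ is a complete intersection,
and $I'(u)=K(u):I(u)$. This condition is symmetric in $I(u)$ and~$I'(u)$.
The vector~$v$ is linked, its three ideals being equal to~$S$.

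\begin{prop}\label{prop-linked}
Let $u$ be linked, and let $\gamma$ belong to $L(S)$ or to~$L'(S)$.
If $K(\gamma u)$ is a complete intersection, then $\gamma u$ is linked.
\end{prop}

\begin{proof}
By symmetry take $\gamma\in L(S)$, so that $I(\gamma u)=I(u)$.
By Lemmas\,\ref{lem-Koszul} and\,\ref{lem-quadric}, the equality $I'(u)=K(u):I(u)$ means that
$p_1(u),\ldots,p_t(u)$ generate~$H(f(u))$. This condition is invariant under~$\gamma$.
\end{proof}

\subsection{Leading weights}\label{ssec-lw}

Let $\Omega = W_c\,\omega$. We identify it with the set of minimal representatives of $W_c/W_{c-1}$,
and thus equip it with a length function~$\ell$ and with the Bruhat order, in which $\omega$ is the least element.
We give $\mu\in\Omega$ the mass~$x^{\ell(\mu)}$. The total mass is~$\Omega_{d,t}(x)$.

Let $k$ be a field. The Kac--Moody group over~$k$ acts on~$V_k$ and has a Birkhoff decomposition $\coprod_w U^-wB^+$.
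Hence each $u\in\VV(k)$ is obtained from a non-zero vector of some weight $\mu\in\Omega$ by an element of~$U^-$.
As $\mu$ is the highest weight occurring in~$u$, it is unique. We call it the \emph{leading weight} and write $\mu=\lw(u)$.

Let $W_L$ and~$W_{L'}$ be the Weyl groups of $L$ and~$L'$, and let $\Omega_0 = W_L\,\omega = \{\mu_1,\ldots,\mu_{c+d}\}$.
This is a lower set for the Bruhat order, of mass $(1-x^{c+d})/(1-x)$, and
\begin{equation}\label{eq-unit}
f(u)\neq0 \iff \lw(u)\in\Omega_0.
\end{equation}

Given a node~$i$ and $\mu\in\Omega$, let $\mu^\downarrow$ be the shorter and $\mu^\uparrow$ the longer of $\mu$ and~$s_i\mu$.
Either they coincide, or their lengths differ by one. Both $\mu\mapsto\mu^\downarrow$ and $\mu\mapsto\mu^\uparrow$
preserve the Bruhat order, by the lifting property\,\cite[Prop.\,2.2.7 and 2.5.1]{BB}.

\begin{lemma}\label{lem-panel}
Let $\mu=\lw(u)$, and let $\gamma$ belong to the group $\SL_2(k)$ of the node~$i$.
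Then $\lw(\gamma u)=\mu^\uparrow$ for $\gamma$ in one coset $B_i^-\gamma_0$ of the lower triangular subgroup,
and $\lw(\gamma u)=\mu^\downarrow$ for all other~$\gamma$.
\end{lemma}

\begin{proof}
By the Levi decomposition, $U^-$ is the product of the root group of~$-\alpha_i$ and of a subgroup~$U_i^-$ normalized by~$\SL_2(k)$.
We may therefore write $u = n\gamma_0^{-1}w$, with $n\in U_i^-$, $\gamma_0\in\SL_2(k)$ and $w$ of weight~$\mu^\uparrow$.
Then $\lw(\gamma u)=\lw(\gamma\gamma_0^{-1}w)$.
The line~$kw$ is stable under~$B_i^-$, and $\SL_2(k) = B_i^-\sqcup B_i^-s_iB_i^-$. The lemma follows.
\end{proof}

For a function $\varphi$ on~$\Omega$, let $(Q\varphi)(\mu)$ be the average of~$\varphi$ over the finite set~$W_L\,\mu$,
with respect to the masses. Define $Q'$ in the same way from~$W_{L'}$.

\begin{prop}\label{prop-average}
Let $k\supseteq\FF_q$, let $u\in\VV(k)$, and let $\gamma$ be uniformly distributed in~$L(\FF_q)$.

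(a) If $k=\FF_q$, then $\EE\,\varphi(\lw(\gamma u)) = (Q\varphi)(\lw(u))$ for every function~$\varphi$.

(b) If $\varphi$ is increasing for the Bruhat order, then so is~$Q\varphi$, and
$\EE\,\varphi(\lw(\gamma u)) \leq (Q\varphi)(\lw(u))$.

The same statements hold for $L'$ and~$Q'$.
\end{prop}

\begin{proof}
First let $\gamma$ be uniform in the group $\SL_2(\FF_q)$ of a node~$i$, and put
\[
(Q_i\varphi)(\mu) = \frac{q\,\varphi(\mu^\downarrow)+\varphi(\mu^\uparrow)}{q+1} \, .
\]
The exceptional coset of Lemma\,\ref{lem-panel} has probability $0$ or $1/(q+1)$, and the second case holds if $k=\FF_q$.
So (a) and~(b) are true with~$Q_i$ in place of~$Q$.

Now run repeatedly through the nodes of~$L$, making independent choices. The product of the chosen elements tends in law
to a uniform element of $\SL_{c+d}(\FF_q)$. On each $W_L$-orbit the $Q_i$ are orthogonal projections whose common
fixed functions are the constants, so their product tends to~$Q$. Finally, diagonal matrices do not change leading weights.
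\end{proof}

The operator $QQ'$ defines a Markov chain on the set of $W_L$-orbits in~$\Omega$, which we call the \emph{Coxeter chain}.
It is reversible for the masses of the orbits and has positive holding probabilities.
It is irreducible since $W_L$ and~$W_{L'}$ generate~$W_c$.
Its total mass is at most $\Omega_\infty(x)$, which is finite by Proposition\,\ref{prop-growth}.

\section{The mass of the class of complete intersections}\label{sec-licci}

\subsection{A weighted formula}

\begin{theorem}\label{th-weighted}
For all $d,t\geq1$ we have
\[
\sum_{I \;\mathrm{licci}} \frac{\theta_{c+d}(g(I)) \, \theta_t(r(I))}{|R/I|^c} = (1-x) \, \frac{W_c(x)}{W_{c-1}(x)} \, ,
\]
where $x=q^{-1}$ and the sum includes the unit ideal.
\end{theorem}

Letting $d,t\to\infty$, we obtain Theorem\,\ref{th-main}\,(b) by monotone convergence and Proposition\,\ref{prop-growth}.

\begin{exa}
For $c=3$ and $d=t=2$ the two groups are of types $E_6$ and~$A_5$. The sum involves the licci ideals
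with at most five generators and type at most two. Its value is
\[
\frac{(1-x^8)(1-x^9)(1-x^{12})}{(1-x^3)(1-x^4)} \, .
\]
\end{exa}

\subsection{The ideals reached by the truncated chain}

A bar will denote reduction modulo the maximal ideal.

\begin{lemma}\label{lem-class}
The ideals reached from~$R$ with positive probability, after an even number of steps of the $(d,t)$-chain,
are the licci ideals~$I$ with $\pi(I)>0$.
\end{lemma}

\begin{proof}
One inclusion is clear. Let $I$ be licci with $\pi(I)>0$. Since $R$ is linked to itself, there is a chain of links
of even length from $R$ to~$I$. Use the module of Section\,\ref{sec-model} with parameters $(D,D)$ instead of~$(d,t)$.
For $D$ large, the generators of each linking ideal extend to a generating $(c+D)$-tuple of the ideal being linked.
By Proposition\,\ref{prop-linked} we can thus follow the chain starting from~$v$, and we get a linked vector~$u$ with $I(u)=I$.

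Suppose that $I\neq R$. We claim that there is $\gamma\in L(R)$ such that
\begin{itemize}
\item[(i)] $\lw(\bar\gamma\bar u)$ is the shortest element of its $W_L$-orbit,
\item[(ii)] the first $c$ entries of $\gamma f(u)$ are linearly independent in~$I/\mm I$,
\item[(iii)] these entries generate an open ideal.
\end{itemize}
In a basis of~$I/\mm I$, the entries of~$f(u)$ are the rows of a matrix of rank $g=g(I)\geq c$.
Let $w\in\Lambda^g\FF_q^{c+D}$ be the exterior product of its columns.
Condition~(ii) holds if the leading weight of~$\bar\gamma w$ is that of $e_1\wedge\cdots\wedge e_g$.
Lemma\,\ref{lem-panel} applies to~$w$ as well, with the same proof.
As there are $q+1\geq3$ cosets, at each node we can avoid the exceptional cosets of both vectors.
Doing so along a reduced word for the longest element of~$W_L$ yields~$\bar\gamma$ satisfying (i) and~(ii).
Almost every lift of~$\bar\gamma$ satisfies~(iii).

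By~(ii) and\,\eqref{eq-gr}, the link $I'=I'(\gamma u)$ has $r(I')=g(I)-c\leq d$.
Hence $\PP_{d,t}(I\to I')>0$ and $\pi'(I')>0$. Repeat the construction with $L'$ and~$L$ alternately, as long as the current ideal is proper.
An element of~$\Omega$ which is shortest in both of its orbits is dominant, hence equal to~$\omega$.
So the length of the leading weight decreases until we reach the unit ideal.
After one more link of~$R$ with itself if necessary, the number of steps is even. We conclude by reversibility.
\end{proof}

\subsection{Proof of Theorem\,\ref{th-weighted}}

Put $u_0=v$ and $u_m=\gamma_m u_{m-1}$, where the $\gamma_m$ are independent and Haar distributed,
in~$L(R)$ for $m$~odd and in~$L'(R)$ for $m$~even.
By Lemma\,\ref{lem-Haar} and Proposition\,\ref{prop-linked}, almost surely all the~$u_m$ are linked.
Therefore $I(u_0), I'(u_1), I(u_2),\ldots$ is the $(d,t)$-chain started at~$R$.

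Let $\Sigma$ be the sum to be computed. By Lemma\,\ref{lem-class} and Section\,\ref{ssec-random},
\[
\lim_{m\to\infty} \PP\bigl(I(u_{2m})=R\bigr) = \frac{\pi(R)}{\Sigma} = \frac{1-x^{c+d}}{\Sigma} \, .
\]
On the other hand, by\,\eqref{eq-unit} we have $I(u_{2m})=R$ if and only if $\lw(\bar u_{2m})\in\Omega_0$.
By Proposition\,\ref{prop-average}\,(a), the probability of this event is that of the Coxeter chain being back at~$\Omega_0$
after $m$~steps. It tends to
\[
\frac{1-x^{c+d}}{(1-x)\,\Omega_{d,t}(x)} \, .
\]
Comparing the two limits proves the theorem. \qed

\section{The mass of an arbitrary linkage class}\label{sec-general}

Fix an open ideal~$I_0$, with linkage class~$\CC$. Its links need not come from vectors of~$\VV(R)$.
We shall see that they all lie in an ideal~$N$, and that their images in the fibre cone of~$N$ are governed by such vectors.
This keeps random links from escaping to infinity.

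\subsection{The content of a linkage class}

For a finite set~$Y$ of indeterminates, let $R(Y)$ be the localization of~$R[Y]$ at~$\mm R[Y]$.
It is a Gorenstein local ring of dimension~$c$. For an ideal~$\mathfrak a$ of~$R$, a polynomial belongs to~$\mathfrak aR(Y)$
if and only if its coefficients belong to~$\mathfrak a$.

Let $N$ be the ideal of~$R$ generated by the coefficients of all polynomials which belong, for some~$Y$, to an ideal
in the linkage class of~$I_0R(Y)$. It contains every member of~$\CC$, hence is open.
It plays the part of the ideal defining the non-licci locus in\,\cite{GNW2}.

By an \emph{extension} we mean a ring $R' = R(Y)[T]_{(\mm,T)}$, where $T$ is another finite set of indeterminates.

\begin{lemma}\label{lem-content}
Let $R'$ be an extension, and let $\phi$ be an $m$-tuple, $m\geq c$, generating an ideal in the linkage class of~$I_0R'$.
Then the coordinates of~$\phi$ and those of any $p\in Z(\phi)$ belong to~$NR'$.
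\end{lemma}

\begin{proof}
The localization of~$R'$ at~$\mm R'$ is $R(Y,T)$, and $NR(Y,T)\cap R' = NR'$. So we may assume that $R'=R(Y)$.
The assertion on~$\phi$ then holds by definition.

Let $G$ be an $m\times m$ matrix of new indeterminates. The first $c$ entries of~$G\phi$ generate a complete intersection in~$R(Y,G)$.
By Lemma\,\ref{lem-Koszul}, the element $(Gp)^0$ belongs to the corresponding link, hence to~$NR(Y,G)$.
It is the sum of the coordinates of~$p$ multiplied by the maximal minors of the first $c$ rows of~$G$.
Up to sign, these coordinates are thus its coefficients as a polynomial in~$G$, and they lie in~$NR(Y)$.
\end{proof}

Let $\Bbbk$ be an algebraic closure of~$\FF_q$. A \emph{point} is a homomorphism of $\FF_q$-algebras
\[
\lambda : \bigoplus_{i\geq0} N^i/\mm N^i \longrightarrow \Bbbk
\]
which is non-zero in degree one. There are countably many points. For an ideal $J\subseteq N$, the notation $\lambda(J)$
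refers to the image of~$J$ in degree one.

\begin{lemma}\label{lem-reduction}
If $J\subseteq N$ and $\lambda(J)\neq0$ for every point~$\lambda$, then $J$ is open.
\end{lemma}

\begin{proof}
By the Nullstellensatz, $N^{i+1}=JN^i+\mm N^{i+1}$ for large~$i$. Nakayama's lemma gives $N^{i+1}\subseteq J$.
\end{proof}

\subsection{Lifting links to vectors}\label{ssec-lift}

Fix a point~$\lambda$ and a set~$Y$, and take $t=d$. To an extension~$R'$ we attach the regular local ring
$S'=\Bbbk(Y)[T]_{(T)}$, whose residue field is~$\Bbbk(Y)$.
Applying $\lambda$ to coefficients gives maps from $R'$, $NR'$ and~$N^2R'$ to~$S'$, compatible with products.
In the situation of Lemma\,\ref{lem-content} we thus have $\lambda(\phi)\wedge\lambda(p)=0$, that is,
$\lambda(Z(\phi))\subseteq Z(\lambda(\phi))$.

Let $J$ be an ideal in the linkage class of~$I_0R(Y)$, with $g(J)\leq c+d$ and $r(J)\leq d$.
A \emph{lifting} of~$J$ consists of an extension~$R'$, an ideal $\tilde J$ in the linkage class of~$I_0R'$,
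and a linked vector $u\in\VV(S')$, such that
\begin{itemize}
\item[(L1)] the image of~$\tilde J$ in $R'/(T)=R(Y)$ is~$J$;
\item[(L2)] if $\phi$ is a $(c+d)$-tuple generating~$\tilde J$, then $\lambda(Z(\phi))$ generates $H(\lambda(\phi))$;
\item[(L3)] $I(u)=\lambda(\tilde J)S'$.
\end{itemize}
A \emph{primed lifting} is defined in the same way, with $I'(u)$ in place of~$I(u)$.

Condition~(L1) implies that $T$ is a regular sequence on the Cohen--Macaulay ring $R'/\tilde J$, unless this ring is zero.
Hence $J=\tilde J/(T)\tilde J$, the ideals $J$ and~$\tilde J$ have the same type, and generating tuples of~$J$ lift
to generating tuples of~$\tilde J$. It is enough to check~(L2) for one tuple.
By flatness, a lifting remains a lifting when we enlarge~$T$.
By\,\eqref{eq-unit},
\begin{equation}\label{eq-detect}
\lambda(J)\neq0 \iff \lw(\bar u)\in\Omega_0 .
\end{equation}
If $\lambda(J)\neq0$, then $J$ has the \emph{trivial lifting}, given by $T=\emptyset$, $\tilde J=J$ and $u=v$;
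here $H(\lambda(\phi))=0$.

\begin{lemma}\label{lem-lift}
Suppose given a lifting $(R',\tilde J,u)$ of~$J$ and a $(c+d)$-tuple~$\psi$ generating~$J$.
There is a vector $w\in\VV(\Bbbk(Y))$, with $\lw(w)\in W_L\lw(\bar u)$, having the following property.
For every $\gamma\in L(R)$ such that the first $c$ entries of~$\gamma\psi$ generate a complete intersection~$K$,
the link $K:J$ has a primed lifting whose vector reduces to~$\bar\gamma w$.
The same holds with primed and unprimed objects exchanged.
\end{lemma}

\begin{proof}
Lift $\psi$ to a tuple~$\phi$ generating~$\tilde J$. After replacing $u$ by a translate under~$L(S')$,
we have $f(u)=\lambda(\phi)$. The translate need not be linked, but by the proof of Proposition\,\ref{prop-linked}
the $p_j(u)$ still generate~$H(f(u))$. Let $w$ be its reduction. The assertion on~$\lw(w)$ follows from Lemma\,\ref{lem-panel}.

Enlarge $T$ by the entries of a square matrix~$G$ of size $c+d$, and keep the notation $R'$, $S'$, $\tilde J$.
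Put $\tilde\gamma=\gamma+G\in L(R')$. Let $\tilde K$ be generated by the first $c$ entries of~$\tilde\gamma\phi$, and set
\[
\tilde J_1=\tilde K:\tilde J, \qquad u_1=\lambda(\tilde\gamma)\,u .
\]
Then $\bar u_1=\bar\gamma w$. Let us check that this is a primed lifting of~$K:J$.

Since $\tilde K$ reduces to~$K$ modulo~$T$, it is a complete intersection, and $T$ is a regular sequence on~$R'/\tilde J_1$
if this ring is non-zero. Thus the image of $\tilde J_1/\tilde K$ in $R(Y)/K$ is the reduction modulo~$T$
of the canonical module of~$R'/\tilde J$. It has the same length as $R(Y)/J$, hence as $(K:J)/K$, in which it is contained.
This proves~(L1).

The ideal $K(u_1)=\lambda(\tilde K)S'$ is generated by $c$ generic linear combinations of generators of the admissible ideal~$I(u)$.
Outside the zero set of~$I(u)$, which has codimension at least~$c$, they are independent linear equations in~$G$.
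So $K(u_1)$ is a complete intersection, and $u_1$ is linked.
Apply Lemma\,\ref{lem-Koszul} to $\tilde\gamma\phi$ and to~$\lambda(\tilde\gamma\phi)$. Together with~(L2) for~$\tilde J$, it gives
\[
\lambda(\tilde J_1)S' = \lambda(\tilde K)S' : \lambda(\tilde J)S' = K(u_1):I(u_1) = I'(u_1),
\]
which is~(L3).

Finally, as $g(\tilde J_1/\tilde K)=r(\tilde J)\leq d$, there is a $(c+d)$-tuple~$\phi_1$ generating~$\tilde J_1$
whose first $c$ entries generate~$\tilde K$. By Lemma\,\ref{lem-Koszul}, the elements $p^0$ with $p\in Z(\phi_1)$ form
the ideal $\tilde K:\tilde J_1=\tilde J$. Their images under~$\lambda$ generate $I(u_1)=K(u_1):I'(u_1)$.
By the same lemma, $\lambda(Z(\phi_1))$ generates $H(\lambda(\phi_1))$. This proves~(L2).
\end{proof}

\subsection{Return times}

For a sequence of links $J_0,J_1,\ldots$ in~$\CC$, let $\tau$ be the least $j\geq1$ such that $\lambda(J_{2j})\neq0$.
We write $\PP^I$ for the law of random linkage started at~$I$, and $\PP^I_{d,d}$ for that of the $(d,d)$-chain.

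\begin{prop}\label{prop-return}
Let $\lambda$ be a point.

(a) There is an ideal $I_\lambda\in\CC$, joined to~$I_0$ by an even number of links, such that $\lambda(I_\lambda)\neq0$.

(b) There is a summable sequence $(\eta_j)$ such that $\PP^I(\tau>j)\leq\eta_j$ for all~$j$ and all $I\in\CC$ with $\lambda(I)\neq0$.
\end{prop}

\begin{proof}
Let $\chi$ be the indicator function of $\Omega\setminus\Omega_0$. Put $h_0=1$ and $h_j=QQ'(\chi h_{j-1})$.
Thus $h_j(\mu)$ is the probability that the Coxeter chain started at~$W_L\,\mu$ avoids~$\Omega_0$ at the times $1,\ldots,j$.
By Proposition\,\ref{prop-average}\,(b), the functions~$h_j$ are increasing. We claim that if $I\in\CC$ and $IR(Y)$ has a lifting
with vector~$u$, then
\begin{equation}\label{eq-compare}
\PP^I_{d,d}(\tau>j)\leq h_j(\lw(\bar u)).
\end{equation}
We argue by induction on~$j$. Perform two steps of the chain, with matrices $\gamma\in L(R)$ and $\gamma'\in L'(R)$,
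and apply Lemma\,\ref{lem-lift} twice, taking tuples~$\psi$ with entries in~$R$.
The resulting ideal has a lifting whose vector reduces to $\bar\gamma'w'$, where $w'$ does not depend on~$\gamma'$
and $\lw(w')\in W_{L'}\lw(\bar\gamma w)$.
By\,\eqref{eq-detect} and induction, the conditional probability that $\tau>j$ is at most $(\chi h_{j-1})(\lw(\bar\gamma'w'))$.
Average over~$\gamma'$ and then over~$\gamma$, using Proposition\,\ref{prop-average}\,(b) with $k=\Bbbk(Y)$.
Since $Q'\varphi$ and~$Q\varphi$ are constant on the orbits of $W_{L'}$ and~$W_L$ respectively, we obtain\,\eqref{eq-compare}.

(a) By the definition of~$N$, there are a set~$Y$ and an ideal~$J$ in the linkage class of~$I_0R(Y)$ with $\lambda(J)\neq0$.
A link of~$J$ by generic combinations of its generators has the same property. So, enlarging~$Y$,
we may assume that $J$ is joined to~$I_0R(Y)$ by an even number of links.
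For $d$ large, start from the trivial lifting of~$J$ and follow these links by means of Lemma\,\ref{lem-lift}, with $\gamma=1$.
We get a lifting of~$I_0R(Y)$. The Coxeter chain is recurrent, so that $h_j\to0$ pointwise.
By\,\eqref{eq-compare}, the time $\tau$ is almost surely finite for the $(d,d)$-chain started at~$I_0$.

(b) Apply\,\eqref{eq-compare} to the trivial lifting, with $Y=\emptyset$, and let $d\to\infty$.
We obtain the bound with $\eta_j=\liminf_d h_j(\omega)$.
Now $\sum_j h_j(\omega)$ is the mean return time of the Coxeter chain to~$\Omega_0$, which is at most~$\Omega_\infty(x)$
for every~$d$. By Fatou's lemma, $\sum_j\eta_j\leq\Omega_\infty(x)<\infty$.
\end{proof}

\subsection{Proof of Theorem\,\ref{th-main}\,(a)}

Let $I_0,I_1,\ldots$ be successive random links, and let $f^{(m)}\in I_m^{\oplus c}$ be the tuple linking $I_m$ to~$I_{m+1}$.
We first show that for every point~$\lambda$,
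\begin{equation}\label{eq-tight}
\lim_{l\to\infty} \, \sup_m \, \PP^{I_0}\bigl(\lambda(I_{2j})=0 \text{ for } m\leq j\leq m+l\bigr) = 0 .
\end{equation}
If the chain starts at~$I_\lambda$ instead of~$I_0$, decompose the event according to the last $j<m$ with $\lambda(I_{2j})\neq0$.
By Proposition\,\ref{prop-return}\,(b), its probability is at most $\sum_{j>l}\eta_j$.
The chain goes from $I_\lambda$ to~$I_0$ in some even number of steps with a probability $\delta>0$.
So the supremum in\,\eqref{eq-tight} is at most $\delta^{-1}\sum_{j>l}\eta_j$, which tends to zero.

Suppose now that $\mass(\CC)=\infty$. By\,\eqref{eq-walk} and the symmetry of~$\nu$, the ideals evenly linked to~$I_0$
and the ideals oddly linked to~$I_0$ have the same total mass, which is therefore infinite.
Hence $\PP(I_m=J)\to0$ for every~$J$. As only finitely many ideals contain~$\mm^a$, we get
\begin{equation}\label{eq-escape}
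\lim_{m\to\infty}\PP(I_m\supseteq\mm^a)=0 \quad\text{for all } a.
\end{equation}

The set of all ideals of~$R$ is the inverse limit of the finite sets of ideals of the rings~$R/\mm^a$,
hence a compact metrizable space. Take a weak limit of a subsequence of the Ces\`aro averages, over~$m$, of the laws
of the sequences $(I_{m+j},f^{(m+j)})_{j\geq0}$. It is the law of a stationary sequence $(J_j,\phi_j)_{j\geq0}$,
which has the following properties almost surely.

(1) \emph{The ideal $J_0$ is not open.}
By Nakayama's lemma, the condition $J\supseteq\mm^a$ depends only on $J$ modulo~$\mm^{a+1}$.
So it defines an open and closed set, and we may pass to the limit in\,\eqref{eq-escape}.

(2) \emph{The ideal $\sum_j J_j$ is open.}
The conditions $J\subseteq N$ and $\lambda(J)=0$ depend only on $J$ modulo~$\mm N$. Thus all the $J_j$ lie in~$N$,
and by\,\eqref{eq-tight}, for each of the countably many points~$\lambda$, some $\lambda(J_j)$ is non-zero.
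Lemma\,\ref{lem-reduction} applies.

(3) \emph{The ideals $\mathfrak r_j=\sqrt{J_j}\cap\mm$ form an increasing sequence.}
We have $\phi_j\in J_{j+1}^{\oplus c}$, and the conditional law of~$\phi_j$ given~$J_j$ is the Haar measure of~$J_j^{\oplus c}$.
Indeed, both statements can be tested modulo the powers of~$\mm$, where they pass to the limit.
By Lemma\,\ref{lem-Haar}, every non-maximal prime containing~$J_{j+1}$ contains~$J_j$.

For each~$a$, the index $|R/(\mathfrak r_j+\mm^a)|$ is a Borel function of~$J_j$: for fixed~$e$, the ideals containing
the $e$-th power of some element of a given coset of~$\mm^a$ form a closed set.
By~(3) these indices form a non-increasing sequence. As this sequence is stationary, it is almost surely constant.
Hence $\mathfrak r_j=\mathfrak r_0$ for all~$j$.
By~(1) some non-maximal prime~$\mathfrak p$ contains~$J_0$. It contains every~$\mathfrak r_j$, hence every~$J_j$.
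This contradicts~(2). \qed

\section{Proofs of the corollaries}\label{sec-cor}

\subsection{Proof of Corollary\,\ref{cor-genus}}

An ideal of finite codimension of~$A$ is the same as a family of open ideals of the rings~$\widehat A_P$,
almost all equal to the unit ideal. The generating function of the genus is therefore
\[
\mathcal Z(s)=\prod_P \mathcal Z_P(s^{\deg P}), \qquad \mathcal Z_P(s)=\sum_{I\in\CC_P} s^{\,\mathrm{length}(\widehat A_P/I)} .
\]
By Theorem\,\ref{th-main}\,(a), $\mathcal Z_P(q_P^{-c})=\mass(\CC_P)$ is finite.

For almost all~$P$ the class~$\CC_P$ is the licci class. It contains the maximal ideal, so that $\mathcal Z_P(s)=1+s+\cdots$.
The set~$\Omega$ has one element of each length less than~$c$, and two of length~$c$.
Hence $M_c(q_P)=1+q_P^{-c}+O(q_P^{-c-1})$ by Proposition\,\ref{prop-growth}.
Since $\mathcal Z_P$ has non-negative coefficients, the sum of the absolute values of the terms of $(1-s)\mathcal Z_P(s)-1$
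at $s=q_P^{-c}$ is $O(q_P^{-c-1})$.

There are at most $q^{ce}$ maximal ideals of degree~$e$, so $\sum_P q_P^{-c-1}$ converges. Thus the power series
\[
\mathcal H(s)=\prod_P \, (1-s^{\deg P}) \, \mathcal Z_P(s^{\deg P})
\]
converges absolutely at $s=q^{-c}$, where it has a positive value.
We have $\mathcal Z=\zeta\,\mathcal H$, where
\[
\zeta(s)=\prod_P\,(1-s^{\deg P})^{-1}=\prod_{j=0}^c \, (1-q^{c-j}s)^{(-1)^{j+1}\binom cj}
\]
is the zeta function of the torus. The $n$-th coefficient of~$\zeta$, divided by~$q^{cn}$, tends to~$\rho$.
By dominated convergence, that of~$\mathcal Z$, divided by~$q^{cn}$, tends to $\rho\,\mathcal H(q^{-c})=\kappa$. \qed

\begin{rem}
The proof applies to any smooth geometrically irreducible variety of dimension~$c$ over~$\FF_q$,
with $\rho=\lim_{s\to q^{-c}}(1-q^cs)\,\zeta(s)$.
Since Theorem\,\ref{th-main} holds in mixed characteristic, it also applies to the ring $\ZZ[X_1,\ldots,X_{c-1}]$,
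with Dirichlet series in place of power series. The number of ideals of index at most~$B$ in a genus is then asymptotic to
\[
\frac{B^c}{c} \, \prod_P \, (1-q_P^{-c})\mass(\CC_P).
\]
\end{rem}

\subsection{Proof of Corollary\,\ref{cor-Gor}}

By Watanabe\,\cite{Wa}, every Gorenstein ideal of height three in a regular local ring is licci.
Apply Theorem\,\ref{th-weighted} with $c=3$ and $t=1$. The two groups are of types $D_{d+3}$ and~$A_{d+2}$,
so that $\Omega_{d,1}=\prod_{i=1}^{d+2}(1+x^i)$. Letting $d\to\infty$, we obtain
\[
1+(1-x)\sum_{r(I)=1}|R/I|^{-3}=(1-x)\prod_{i\geq1}(1+x^i).
\]
The Gorenstein ideals together with the unit ideal thus have total mass $\prod_{i\geq1}(1+x^i)-x/(1-x)$.
The proof of Corollary\,\ref{cor-genus} now applies without change. \qed

\subsection{Proof of Corollary\,\ref{cor-walk}}

By\,\eqref{eq-walk}, random linkage is irreducible on~$\CC$ and reversible for the weights~$|R/I|^{-c}$.
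Their sum is finite by Theorem\,\ref{th-main}\,(a). The statement is therefore the ergodic theorem for
positive recurrent Markov chains\,\cite[\S\,1.10]{No}. \qed

\end{document}
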